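\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Confdim}{\operatorname{Confdim}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Def}{\medskip\noindent{\bf Definition.} }
\newcommand{\Rem}{\medskip\noindent{\bf Remark:} }

\title{The separation profile of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every hyperbolic group that is not virtually free is shown to have separation profile $n^{1-1/Q+o(1)}$, where $Q$ is the Ahlfors regular conformal dimension of its boundary. Hence conformal dimension is monotone under regular maps between hyperbolic groups. For hyperbolic graphs without symmetry, sharp bounds on the separation exponent are given in terms of $Q$.
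\end{abstract}

\section{Introduction}

The gap theorem of Benjamini, Schramm and Tim\'ar \cite[Theorem 4.2]{BST} concerns hyperbolic graphs of bounded degree. If such a graph is not roughly isometric to a tree, then for arbitrarily large $n$ it has an $n$-vertex subgraph that cannot be halved by deleting fewer than $c\log n$ vertices. The hyperbolic plane shows that the logarithm is best possible, while $\HH^{d+1}$ has separation $n^{1-1/d}$ for $d\ge2$.

Here we find the growth exponent of the separation function for all hyperbolic groups. Our main result, Theorem~\ref{main}, is that
$$
\sep_G(n)=n^{1-1/Q+o(1)},\qquad Q=\Confdim(\partial G),
$$
for every hyperbolic group $G$ that is not virtually free. Definitions are collected in Subsection~\ref{s.def}.

The upper bound is due to Hume, Mackay and Tessera \cite{HMT1,HMT2}. They matched it when the conformal dimension is attained by a metric with a $1$-Poincar\'e inequality, as happens for uniform rank one lattices and for Bourdon's Fuchsian buildings. Much less was known without this hypothesis. The logarithmic gap was extended to finitely presented groups in \cite{HM1}. Lazarovich and Le Coz \cite{LL} showed that a hyperbolic group with logarithmic separation is virtually Fuchsian or splits over a finite or two-ended subgroup. For the one-ended hyperbolic groups that do neither, Hume and Mackay \cite{HM2} and Bensaid, Genevois and Tessera \cite{BGT} proved $\sep_G(n)\ge cn^\epsilon$ with an unspecified $\epsilon>0$. In \cite{HM2} such a bound is deduced whenever $Q>1$ and $G$ is virtually without $2$-torsion. That paper also gets explicit exponents, all below $1/2$, from embedded round trees.

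Sections~\ref{s.paths} and~\ref{s.cuts} contain the tools. For $1<p<Q$ we construct a random path, far from a base point, that is well spread out at all scales simultaneously. Such a path need not produce a subgraph that is hard to cut, since its samples may run parallel to each other. In Section~\ref{s.groups} we overcome this by translating the path, so that a random vertex above it moves to the identity. The path stays spread out, and it now joins two almost independent random points. Using the group to move a thick family of curves is an idea of Bonk and Kleiner \cite{BoK}, who applied it when the conformal dimension is attained.

Section~\ref{s.graphs} treats hyperbolic graphs with no group action. There the exponent lies between
$$
\frac{Q-1}{2Q-1}\qquad\text{and}\qquad\frac{Q-1}{Q},
$$
and both values occur. So the formula for groups does depend on symmetry.

In the last section we deduce that conformal dimension cannot decrease under a regular map between hyperbolic groups, and that it equals the critical exponent of the Poincar\'e profiles. This answers a question from \cite{HM2}, and the question about groups in \cite[Question 8.6]{HMT2}.

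\subsection{Some definitions}\label{s.def}

Infinite graphs are connected and have bounded degree. The letters $C,c$ denote positive constants that may change from line to line. They may depend on the graph, on the metric chosen on its boundary, and on exponents such as $p$ and $s$, but not on the parameters $n,K,N,t,\rho$ used below.

\Def For a finite graph $U$, let $\cut(U)$ be the least number of vertices whose removal leaves no component with more than $|U|/2$ vertices. The {\bf separation function} $\sep_X(n)$ is the maximum of $\cut(U)$ over subgraphs $U\subset X$ with at most $n$ vertices. A map between graphs is {\bf regular} if it is Lipschitz and its fibers have bounded size.

\medskip
A regular map $X\to Y$ gives $\sep_X(n)\le C\sep_Y(Cn)$ \cite[Lemma 1.3]{BST}. This applies in particular to rough isometries (quasi-isometries).

We write $d$ for graph distance, $[x,y]$ for a geodesic, and
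$$(x|y)_w=\tfrac12\big(d(w,x)+d(w,y)-d(x,y)\big).$$
In a hyperbolic graph we fix an integer $\delta\ge1$ so large that the following standard facts hold for all vertices and all geodesics \cite[III.H]{BH}.
\begin{itemize}
\item[(H1)] Each side of a geodesic triangle lies within $\delta$ of the other two. Also $(x|y)_w\le d(w,[x,y])\le (x|y)_w+\delta$.
\item[(H2)] $(x|z)_w\ge\min\{(x|y)_w,(y|z)_w\}-\delta$.
\item[(H3)] If $y,y'$ are equal or adjacent, then vertices of $[o,y]$ and $[o,y']$ at the same distance from $o$ are within $\delta$ of each other.
\item[(H4)] Let $z\in[o,y]$. If $(y|u)_o\ge d(o,z)-1$, then $(o|u)_z\le\delta$. If $(y|u)_o\le d(o,z)+1$, then $(y|u)_z\le\delta$.
\end{itemize}
We also use the Morse lemma: quasi-geodesics stay close to geodesics. In any graph, $(x|y)_w$ does not increase when $x$ moves toward $w$ along a geodesic, or when $w$ moves toward $x$.

\Def A compact metric space $Z$ is {\bf $s$-regular} if it carries a measure giving each ball of radius $R\le\operatorname{diam}Z$ mass comparable to $R^s$. Its (Ahlfors regular) {\bf conformal dimension} $\Confdim(Z)$ is the infimum of the $s>0$ for which $Z$ is quasisymmetric to an $s$-regular space.

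\medskip
Every $s>\Confdim(Z)$ occurs, by taking powers of a metric. We write $|\xi-\eta|$ for distance in $Z$, and normalize so that $\operatorname{diam}Z<1$.

\Def Let $Z$ be $s$-regular, and let $Z_j$ be a maximal $10^{-j}$-separated subset, $j\ge0$. The {\bf cone} $Y$ over $Z$ has vertices $x=(z,j)$ with $z\in Z_j$. We call $j$ the {\bf level} of $x$, and put $\xi_x=z$ and $r(x)=10^{-j}$. Two vertices $x,y$ are adjacent if their levels differ by at most one and the closed balls $\bar B(\xi_x,10r(x))$ and $\bar B(\xi_y,10r(y))$ meet.

\medskip
We say that $x$ lies in a subset of $Z$ if $\xi_x$ does. Level $0$ consists of a root $o$. For each other vertex $y$ choose a {\it parent} $x$, one level up, with $|\xi_x-\xi_y|\le r(x)$. The ancestors $x$ of $y$, including $y$ itself, form a geodesic and satisfy $|\xi_x-\xi_y|\le 2r(x)$. An edge at $y$ changes $\xi$ by at most $110r(y)$.

A ball of radius $R\ge10^{-j}$ contains at most $C(10^jR)^s$ vertices of level $j$. Suppose that $s>1$, and that $F$ is a set of vertices with $r\le CR$, all in one ball of radius $CR$. Filling the levels from the top gives
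\begin{equation}\label{box}
\sum_{y\in F}\frac{r(y)}R\le C|F|^{1-1/s}.
\end{equation}

We need the following standard facts \cite[Section 2]{BP}, \cite{BS}, \cite[Corollary 14.15]{He}. The cone is hyperbolic, has bounded degree, and
\begin{equation}\label{cone}
10^{-(x|y)_o}\asymp|\xi_x-\xi_y|+r(x)+r(y),
\end{equation}
where $\asymp$ is equality up to constant factors. Call a hyperbolic graph $X$ {\bf full} if all its vertices are within bounded distance of geodesic rays from one vertex, and $\partial X$ is uniformly perfect with more than one point. Cayley graphs of non-elementary hyperbolic groups are full. If $X$ is full, then $\Confdim(\partial X)<\infty$, and $X$ is roughly isometric to the cone over any $s$-regular space quasisymmetric to $\partial X$.

\section{Random paths}\label{s.paths}

\noindent{\bf Definition.} The {\bf hull} $H_o(\Gamma)$ of a set of vertices $\Gamma$ is the union of all geodesics from the vertex $o$ to points of $\Gamma$. The {\bf energy} of a random finite set $\Gamma$ is
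$$
\EE_q(\Gamma,o)=\sum_x\PP\big(x\in H_o(\Gamma)\big)^q .
$$

Degrees are bounded, so replacing the hull by a bounded neighborhood of it changes the sum by a bounded factor. Throughout, $q=p/(p-1)$.

\begin{proposition}\label{paths}
Let $Y$ be the cone over $Z$, and let $1<p<Q=\Confdim(Z)$. For arbitrarily large $K$ there are a vertex $x_0$ and a random path $\gamma$, lying $K$ levels below $x_0$ and inside $B(\xi_{x_0},5r(x_0))$, whose endpoints $y_0,y_1$ satisfy $|\xi_{y_0}-\xi_{y_1}|\ge r(x_0)$, and such that
$$\EE_q(\gamma,x_0)\le C.$$
\end{proposition}

For $x$ of level $j$ and $k\ge0$, let $\mathcal F(x,k)$ be the family of simple paths in level $j+k$ that start in $\bar B(\xi_x,3r(x))$ and stop on first leaving $B(\xi_x,4r(x))$. These paths lie in $B(\xi_x,25r(x))$. Let $\Mod_p(x,k)$ be the minimum of $\sum_yf(y)^p$ over functions $f\ge0$ whose sum along each of them is at least $1$. Put $M_k(p)=\sup_x\Mod_p(x,k)$, which is finite.

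The next theorem is due to Carrasco Piaggio \cite{Ca}, and independently to Keith and Kleiner. We use the normalization of \cite{Cav}.

\begin{theorem}\label{carrasco}
$Q=\inf\{p:\liminf_{k\to\infty}M_k(p)=0\}$.
\end{theorem}

The first half of the following proof is in the spirit of Keith and Laakso \cite{KL} and of the submultiplicativity argument in \cite{BK}. The second half passes from a bound at each level to a bound on all levels together.

\begin{proof}[Proof of Proposition~\ref{paths}]
Write $M_k=M_k(p)$. By Theorem~\ref{carrasco}, $\liminf M_k>0$. Hence infinitely many $K$ satisfy
$$M_k\le CM_K\qquad\text{for all }k\le K.$$
Indeed, if the sequence is unbounded take its record values, and otherwise take any large $K$. Fix such a large $K$, and a vertex $x_0$, of level $i$, with $\Mod_p(x_0,K)\ge M_K/2$. By the minimax theorem,
$$
\Mod_p(x_0,K)^{-1/p}=\max_{f\ge0,\ \|f\|_p\le1}\ \min_{\gamma}\sum_{y\in\gamma}f(y)=\min\|\mu\|_q ,
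$$
where the last minimum is over the laws of a random $\gamma\in\mathcal F(x_0,K)$, and $\mu(y)=\PP(y\in\gamma)$. Take a minimizing law. Then $\gamma$ has the required position and endpoints. Let $\sigma$ be the probability measure $\mu^q/\|\mu\|_q^q$ on level $i+K$. For $x$ of level $j\in[i,i+K]$, set
$$w(x)=\PP\big(\gamma\text{ meets }\bar B(\xi_x,3r(x))\big).$$

Suppose $j>i$. One endpoint of $\gamma$ is outside $B(\xi_x,4r(x))$. So if $\gamma$ meets $\bar B(\xi_x,3r(x))$, it contains a member of $\mathcal F(x,i+K-j)$. Let $f$ be optimal for that family. It is supported in $B=B(\xi_x,25r(x))$, and H\"older's inequality gives
$$w(x)\le\sum_y f(y)\mu(y)\le M_{i+K-j}^{1/p}\,(2/M_K)^{1/p}\,\sigma(B)^{1/q}.$$
Thus
\begin{equation}\label{frost}
w(x)^q\le C\sigma\big(B(\xi_x,25r(x))\big).
\end{equation}

We claim that
\begin{equation}\label{weak}
|\{x:w(x)>t\}|\le Ct^{-q}\qquad(0<t<1).
\end{equation}
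Let $b$ bound the number of vertices of any level $j$ in a ball of radius $7\cdot10^{-j}$, and fix $\ell$ with $10^\ell\ge200b$. Level $i$ has boundedly many vertices with $w>0$. On each of the last $\ell$ levels we have $\sum w^q\le C$, by (\ref{frost}). So it remains to count the $x$ with $w(x)>t$ and level $j\in(i,i+K-\ell]$.

Fix such an $x$, and write $r=r(x)$ and $r'=10^{-\ell}r$. If $\gamma$ meets $\bar B(\xi_x,3r)$, it travels from there to distance $4r$ from $\xi_x$, in steps of size at most $20r'$. Taking ancestors of suitable vertices of $\gamma$, we find $u_0,\dots,u_b$ of level $j+\ell$ such that $\gamma$ meets every $\bar B(\xi_{u_h},3r')$ and
$$\big|\,|\xi_{u_h}-\xi_x|-(3+h/b)r\,\big|\le22r'\qquad(0\le h\le b).$$
There are boundedly many such tuples. Hence one of them has $w(u_h)\ge ct$ for every $h$.

Let $\hat\sigma(u)$ be the $\sigma$-mass of the descendants of $u$. By (\ref{frost}), for each $h$ there is a $u_h'$ of level $j+\ell$ with $|\xi_{u_h'}-\xi_{u_h}|\le27r'$ and $\hat\sigma(u_h')\ge c_1t^q$, where $c_1>0$ is a constant. These $b+1$ vertices are distinct, since $49r'<r/(2b)$. Their ancestors of level $j$ lie in $B(\xi_x,7r)$, so two of these ancestors coincide. Therefore the tree
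$$T=\{u:\hat\sigma(u)\ge c_1t^q\},$$
with the parent relation as edges, has a vertex with two children within bounded distance of $x$. The leaves of $T$ have disjoint sets of descendants, so there are at most $1/(c_1t^q)$ of them. The vertices with two or more children are fewer still. This proves (\ref{weak}).

Now run the construction with a slightly larger $p$, still below $Q$. Then (\ref{weak}) holds with an exponent smaller than $q$, and summing over dyadic $t$ gives $\sum_xw(x)^q\le C$. Finally, for $y\in\gamma$, the ancestor of $y$ at level $i$ is equal or adjacent to $x_0$. So every $[x_0,y]$ stays within bounded distance of the ancestors of $y$ of level at least $i$. A vertex $x$ is such an ancestor, for some $y\in\gamma$, with probability at most $w(x)$. Hence $\EE_q(\gamma,x_0)\le C$.
\end{proof}

\section{Cutting and rerouting}\label{s.cuts}

A separation bound lets us cut a subgraph into pieces that are small for any given measure.

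\begin{lemma}\label{cutting}
Let $U\subset X$ have at most $n$ vertices, let $\nu$ be a measure on $U$ of mass at most $1$, and let $0<\theta\le1$. There is a set $S$ such that every component of $U-S$ has $\nu$-mass at most $\theta$, and
$$|S|\le(1+\log_2n)\,\sep_X(n)/\theta .$$
If $\sep_X(m)\le C_0m^\alpha$ for all $m$, where $0\le\alpha\le1$, then also
$$|S|\le C_0(1+\log_2n)\,n^\alpha\theta^{\alpha-1}.$$
\end{lemma}

\begin{proof}
In each round, remove an optimal cut from every component of mass greater than $\theta$. After $k$ rounds these components have at most $n2^{-k}$ vertices, so there are at most $1+\log_2n$ rounds. Each round treats at most $1/\theta$ disjoint sets. This gives the first bound, and concavity of $m^\alpha$ gives the second.
\end{proof}

Next we move a random connected set of small energy into a small subgraph, without making any vertex too likely to be used. In a hyperbolic graph with base vertex $o$, fix a geodesic $[o,y]$ for every $y$. Call a set $A$ {\it star-shaped} if $H_o(A)=A$. For such a nonempty $A$ and $y\notin A$, let $\pi(y)$ be the first vertex of $[o,y]$ outside $A$.

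\begin{lemma}\label{route}
Let $\Gamma$ be a random nonempty finite connected set in a hyperbolic graph, with $\EE_q(\Gamma,o)\le E$, and let $0<t<1$. There are a star-shaped set $A\ni o$, an induced subgraph $U$ containing $A$ and its neighbors, and a random set $\Gamma^*\subset U$, such that:
\begin{enumerate}
\item[(i)] $|U|\le CEt^{-q}$;
\item[(ii)] $\PP(x\in\Gamma^*)\le t$ for every $x$;
\item[(iii)] whenever $\Gamma\cap A=\emptyset$, the set $\pi(\Gamma)$ lies in one component of $\Gamma^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the set of $x$ for which
$$\PP\big((o|y)_x\le2\delta\text{ for some }y\in\Gamma\big)>t .$$
It contains $o$. It is star-shaped, because $(o|y)_x$ does not increase as $x$ moves toward $o$. Let $U$ be the $(\delta+1)$-neighborhood of $A$. The event above forces $d(x,H_o(\Gamma))\le3\delta$, which gives (i).

Let $\Gamma^*$ consist of the vertices of $U$ that are within $\delta$ of the complement of $A$, and also within $\delta$ of $H_o(\Gamma)$. If $x$ is within $\delta$ of $x'\notin A$, then $x\in\Gamma^*$ implies $(o|y)_{x'}\le2\delta$ for some $y\in\Gamma$. This gives (ii).

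For (iii), take adjacent $y,y'\in\Gamma$ with $d(o,\pi(y))\le d(o,\pi(y'))$. By (H3), a path of length at most $\delta$ joins $\pi(y)$ to the vertex of $[o,y']$ at the same distance from $o$. This path lies in $\Gamma^*$. Continue along $[o,y']$ to $\pi(y')$. Each vertex met is in $U\cap H_o(\Gamma)$. It either equals $y'$, or is within $\delta$ of a vertex of $[o,y]$ at or beyond $\pi(y)$. In both cases it is within $\delta$ of the complement of $A$, so it lies in $\Gamma^*$.
\end{proof}

Note that $A$ is connected, so it lies within distance $|U|$ of $o$.

The upper bound is known \cite{HMT2}. We include a short proof, by random spheres as in \cite{MTTV}.

\begin{proposition}\label{upper}
If $Y$ is the cone over an $s$-regular space and $s>1$, then $\sep_Y(n)\le Cn^{1-1/s}$.
\end{proposition}

\begin{proof}
Let $|U|=n$. Write $T(x)$ for the set of vertices in $\bar B(\xi_x,4r(x))$ whose level is at least that of $x$. Choose $x$ of largest level $j$ with $|T(x)\cap U|>n/2$. Remove the boundedly many vertices of $T(x)$ of level $j$. The other vertices of $T(x)$ descend from boundedly many vertices $x'$ of level $j+1$. For each such $x'$, choose $\lambda$ uniformly in $[2,4]$, and remove all $y\in U$ of level greater than $j$ with
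$$\big|\,|\xi_y-\xi_{x'}|-\lambda r(x')\,\big|\le110r(y).$$
This includes all vertices of $T(x')\cap U$ of level $j+1$. A component containing a descendant of $x'$ is now confined to $T(x')$, so it has at most $n/2$ vertices. The remaining components miss $T(x)$, so they are also small. Each $y$ is removed with probability at most $Cr(y)/r(x)$. By (\ref{box}), the expected number of removed vertices is at most $Cn^{1-1/s}$.
\end{proof}

\section{Hyperbolic groups}\label{s.groups}

We identify a group with one of its Cayley graphs, and write $o$ for the identity. A hyperbolic group that is not virtually free has a boundary that is not totally disconnected, so its conformal dimension is at least $1$.

\begin{theorem}\label{main}
Let $G$ be a hyperbolic group that is not virtually free, and let $Q=\Confdim(\partial G)$. Then
$$
\lim_{n\to\infty}\frac{\log\sep_G(n)}{\log n}=1-\frac1Q .
$$
\end{theorem}

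Proposition~\ref{upper} gives the upper bound, and settles the case $Q=1$. For the rest of the section fix
$$1<p<Q<s,\qquad \kappa=\frac sp-1>0 .$$
In the end $p$ and $s$ will tend to $Q$, so we may assume that $\kappa$ is as small as we like in terms of $Q$.

Fix an $s$-regular metric on $\partial G$ quasisymmetric to a visual one. Take a rough isometry from $G$ to the corresponding cone $Y$ that sends $o$ to the root, and use it to pull back the functions $\xi$ and $r$ to $G$. They have the following properties.
\begin{itemize}
\item[(a)] If $x,y$ are adjacent, then $r(y)\le Cr(x)$ and $|\xi_x-\xi_y|\le Cr(x)$.
\item[(b)] If $x\in[o,y]$, then $r(y)\le Ce^{-c\,d(x,y)}r(x)$ and $|\xi_x-\xi_y|\le Cr(x)$.
\item[(c)] $|\{x:r(x)\ge\rho\}|\le C\rho^{-s}$ for $0<\rho\le1$.
\item[(d)] If $(x|y)_o\le R$, then $|\xi_x-\xi_y|+r(x)+r(y)\ge c(R)>0$.
\end{itemize}
Here (a) and (c) are inherited from $Y$. For (b), the Morse lemma places the image of $x$ near an ancestor of the image of $y$. For (d), use the Morse lemma and (\ref{cone}). These functions need not be related in any way to the group action.

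\begin{lemma}\label{grouppaths}
There is a constant $R\ge\delta$ such that for every $K$ there is a random path $\gamma$ in $G$ with $d(o,\gamma)\ge K$ and $\EE_q(\gamma,o)\le C$, whose endpoints satisfy $(y_0|y_1)_o\le R$.
\end{lemma}

\begin{proof}
Take the path of Proposition~\ref{paths}. Its vertices are at distance $K$ or $K+1$ from $x_0$. By (\ref{cone}) its endpoints are at distance at least $2K-C$ from each other, so their Gromov product at $x_0$ is bounded. Map the path to $G$ by a rough isometry, and fill the gaps with geodesics. By the Morse lemma, the Gromov product at the image of $x_0$ is still bounded, and the new hull lies in a bounded neighborhood of the image of the old one. Now translate the image of $x_0$ to $o$.
\end{proof}

Let $\rho>0$ be small, and put $L=\log(1/\rho)$. By (a) there is a constant $c_0$ such that, along any path from $o$, the first vertex with $r\le\rho$ has $r\ge c_0\rho$. Set
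$$V=\{x:c_0\rho\le r(x)\le\rho\},\qquad W=\{x:r(x)\ge c_0\rho\}.$$
By (a) and (b), $W$ lies within distance $CL$ of $o$, and $V$ is at distance at least $cL$ from $o$. Summing (c) over dyadic scales gives
\begin{equation}\label{counts}
|V|\le C\rho^{-s},\qquad\Big(\sum_{z\in W}r(z)^p\Big)^{1/p}\le C\rho^{-\kappa}.
\end{equation}
By (H1), for every $u\in G$,
\begin{equation}\label{mult}
|\{z:\ d(o,z)\le CL,\ (o|u)_z\le\delta\}|\le C'L .
\end{equation}

The next lemma samples a point of a path according to length in the boundary.

\begin{lemma}\label{sample}
Let $\gamma$ be a fixed path on which $r\le\rho$, with endpoints satisfying $(y_0|y_1)_o\le R$. If $\rho$ is small enough, there is a random vertex $y\in\gamma$ with
$$\PP(x\in[o,y])\le Cr(x)\qquad\text{for all }x .$$
In particular, the first vertex of $[o,y]$ with $r\le\rho$ lies in $V$, and takes each value with probability at most $C\rho$.
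\end{lemma}

\begin{proof}
By (d), $|\xi_{y_0}-\xi_{y_1}|\ge c(R)/2$. Choose $\tau$ uniformly in $(0,c(R)/2)$, and let $y$ be the first vertex of $\gamma$ with $|\xi_y-\xi_{y_0}|\ge\tau$. By (a), $|\xi_y-\xi_{y_0}|\le\tau+Cr(y)$. If $x\in[o,y]$, then (b) shows that $\tau$ is within $Cr(x)$ of the fixed number $|\xi_x-\xi_{y_0}|$.
\end{proof}

We come to the main step. Since $\rho^2|V\times V|^{1/p}\le C\rho^{-2\kappa}$, part (i) below says that $v$ and $g$ are not far from being independent and uniform in $V$.

\begin{lemma}\label{recenter}
For every small $\rho$ and every $N$, there are random $v,g\in V$ and a random finite connected set $\Gamma$ containing $v^{-1}$ and $g$, such that:
\begin{enumerate}
\item[(i)] $\PP((v,g)\in B)\le CL\rho^2|B|^{1/p}$ for every $B\subset V\times V$;
\item[(ii)] $\EE_q(\Gamma,o)\le CL^q\rho^{-\kappa q}$;
\item[(iii)] if $w\in\Gamma$ and $d(o,w)\le N$, then some geodesic from $o$ to $w$ passes within $C$ of $v^{-1}$ or of $g$.
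\end{enumerate}
\end{lemma}

\begin{proof}
Take $\gamma$ from Lemma~\ref{grouppaths}, with $K$ very large in terms of $\rho$ and $N$. Put $H=H_o(\gamma)$ and $m(x)=\PP(d(x,H)\le\delta)$. Then $\sum_xm(x)^q\le C$.

Given $\gamma$, choose $y\in\gamma$ by Lemma~\ref{sample}. Let $v\in V$ be the first vertex of $[o,y]$ with $r\le\rho$, and let $[o,v]$ denote the initial segment of $[o,y]$. By (H2), some endpoint $y^-$ of $\gamma$ satisfies
$$(y|y^-)_o\le R+\delta<d(o,v).$$
Walk along $\gamma$ from $y$ toward $y^-$, and stop at the first vertex $y'$ with $(y|y')_o\le d(o,v)$. Call this subpath $\gamma'$. Each step changes the Gromov product by at most $1$, so (H4) gives
$$(o|w)_v\le\delta\quad\text{for all }w\in\gamma',\qquad (y|y')_v\le\delta .$$
Thus Lemma~\ref{sample} applies to the translate $v^{-1}\gamma'$, which is still very far from $o$. It gives a random $y^+\in\gamma'$ and a random $g\in V$ on $[o,v^{-1}y^+]$. Conditionally on $\gamma$ and $y$, each value of $g$ has probability at most $C\rho$.

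The vertex $vg$ lies on the geodesic $v[o,v^{-1}y^+]$ from $v$ to $y^+$. By (H1), this geodesic lies within $\delta$ of $H$. Also $(o|vg)_v\le(o|y^+)_v\le\delta$. Let $[vg,y^+]$ be the final segment of this geodesic, and define
$$\Gamma=v^{-1}\big([o,y^-]\cup\gamma\cup[vg,y^+]\big).$$
This set is connected and contains $v^{-1}$ and $g$.

\medskip\noindent{\it Proof of (i).}
Conditioning on $\gamma$ shows that, for $z,h\in V$,
$$\PP(v=z,\ g=h)\le C\rho^2\,m(zh)\,\mathbf 1\{(o|zh)_z\le\delta\}.$$
By (\ref{mult}), each $u\in G$ equals $zh$ for at most $CL$ pairs with $z\in W$ and $(o|zh)_z\le\delta$. Hence
\begin{equation}\label{pairs}
\sum_{z\in W}\sum_{h\in G}m(zh)^q\,\mathbf 1\{(o|zh)_z\le\delta\}\le CL .
\end{equation}
Now (i) follows from H\"older's inequality.

\medskip\noindent{\it Proof of (ii).}
The set $v\Gamma$ lies within $\delta$ of $H$, and $[o,v]\subset H$. By thinness of triangles, $H_v(v\Gamma)$ lies in a bounded neighborhood of $H$. So it suffices to bound $\sum_x\PP(x\in v^{-1}H)^q$.

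For $f,h\in G$, let $P(f,h)$ be the probability that the vertex $z=vf$ satisfies
$$z\in[o,v],\qquad zh\in H,\qquad(o|zh)_z\le\delta .$$
Suppose that $u=vx\in H$. Let $z$ be the vertex of $[o,v]$ at distance $\lfloor(u|v)_o\rfloor$ from $o$, and put $f=v^{-1}z$ and $h=z^{-1}u$. By (H4), $(o|u)_z\le\delta$ and $(v|u)_z\le\delta$. So the event defining $P(f,h)$ occurs. Moreover,
$$fh=x,\qquad d(o,f)\le CL,\qquad (o|x)_f=(v|u)_z\le\delta .$$
For a given $x$, (\ref{mult}) shows that at most $CL$ pairs $(f,h)$ satisfy these three conditions. Therefore
$$
\sum_x\PP(x\in v^{-1}H)^q\le(CL)^{q-1}\sum_{f,h}P(f,h)^q\le(CL)^{q-1}\sum_h\Big(\sum_fP(f,h)\Big)^q .
$$
In the inner sum, change the variable from $f$ to $z=vf$, and note that $[o,v]\subset W$. The event $zh\in H$ depends only on $\gamma$. Given $\gamma$, the event $z\in[o,v]$ has probability at most $Cr(z)$. Thus
\begin{align*}
\sum_fP(f,h)&=\sum_{z\in W}\PP(z\in[o,v],\ zh\in H)\,\mathbf 1\{(o|zh)_z\le\delta\}\\
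&\le C\sum_{z\in W}r(z)\,m(zh)\,\mathbf 1\{(o|zh)_z\le\delta\}\\
&\le C\rho^{-\kappa}\Big(\sum_{z\in W}m(zh)^q\,\mathbf 1\{(o|zh)_z\le\delta\}\Big)^{1/q},
\end{align*}
by H\"older's inequality and (\ref{counts}). Raise this to the power $q$ and sum over $h$. By (\ref{pairs}), we obtain (ii).

\medskip\noindent{\it Proof of (iii).}
The path $v^{-1}\gamma$ is at distance at least $K-CL>N$ from $o$. If $vw\in[vg,y^+]$, then $g$ lies on a geodesic from $o$ to $w$. If $vw\in[o,y^-]$, then
$$(o|w)_{v^{-1}}=(v|vw)_o\le(y|y^-)_o\le R+\delta ,$$
and (H1) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $n$ be large, and define $\rho$ by
$$\rho^{1-2\kappa}=n^{-1/p}.$$
Then $L\asymp\log n$. Take $v,g,\Gamma$ from Lemma~\ref{recenter} with $N=n$. Apply Lemma~\ref{route} to $\Gamma$ with
$$t=C_1L\rho^{-\kappa}n^{-1/q},$$
where the constant $C_1$ is large enough that $|U|\le n$. We have $t<1$ because $\kappa$ is small.

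First we check that $\Gamma$ usually avoids $A$. Lemma~\ref{recenter}(i) and (\ref{counts}) give, for any set $F$,
$$\PP(v^{-1}\in F)+\PP(g\in F)\le CL\rho^2(|V||F|)^{1/p}\le CL\rho^{1-\kappa}|F|^{1/p}.$$
The set $A$ is star-shaped and lies within distance $n$ of $o$. By Lemma~\ref{recenter}(iii), if $\Gamma$ meets $A$, then $v^{-1}$ or $g$ lies in a bounded neighborhood of $A$. That neighborhood has at most $Cn$ vertices. So for large $n$,
$$\PP(\Gamma\cap A\ne\emptyset)\le CL\rho^{1-\kappa}n^{1/p}=CL\rho^\kappa\le1/4 .$$

Define a measure on $U$ by $\nu(x)=|\{h\in V\setminus A:\pi(h)=x\}|/|V|$. Let $S$ be given by Lemma~\ref{cutting}, with
$$\theta=c_2(\rho^{2\kappa}/L)^p$$
for a small constant $c_2$. Let $B$ be the set of $(z,h)\in V\times V$ such that $z^{-1},h\notin A$, and $\pi(z^{-1})$ and $\pi(h)$ lie in the same component of $U-S$. Each $z$ belongs to at most $\theta|V|$ such pairs. Hence
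$$\PP((v,g)\in B)\le CL\rho^2(\theta|V|^2)^{1/p}\le CL\rho^{-2\kappa}\theta^{1/p}\le1/4 .$$

If $\Gamma$ avoids $A$ and $\Gamma^*$ avoids $S$, then $(v,g)\in B$, by Lemma~\ref{route}(iii). So $\Gamma^*$ meets $S$ with probability at least $1/2$. By Lemma~\ref{route}(ii), $t|S|\ge1/2$. Comparing this with the bound on $|S|$ in Lemma~\ref{cutting}, we get
$$\sep_G(n)\ge\frac{c\,\theta}{tL}\ge c\,n^{1-1/p}\rho^{(2p+1)\kappa}L^{-p-2}.$$
Consequently,
$$\liminf_{n\to\infty}\frac{\log\sep_G(n)}{\log n}\ge1-\frac1p-\frac{(2p+1)\kappa}{p(1-2\kappa)}.$$
Let $p\uparrow Q$ and $s\downarrow Q$. Then $\kappa\to0$, and the right side tends to $1-1/Q$.
\end{proof}

\noindent{\bf Remark:} Some error term is needed in Theorem~\ref{main}. Surface groups have $Q=1$ and logarithmic separation, and other groups with $Q=1$ have larger separation \cite{LL}. We do not know whether the lower bound needs one.

\begin{question}
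Is $\sep_G(n)\ge c\,n^{1-1/Q}$ for every hyperbolic group with $Q>1$?
\end{question}

\section{Hyperbolic graphs}\label{s.graphs}

Without a group we cannot translate the random path, and the exponent can be smaller.

\begin{theorem}\label{graphs}
Let $X$ be a full hyperbolic graph, and let $Q=\Confdim(\partial X)$. If $Q\le1$, then $\sep_X(n)=n^{o(1)}$. If $Q>1$, then
$$
\frac{Q-1}{2Q-1}\le\limsup_{n\to\infty}\frac{\log\sep_X(n)}{\log n}\le\frac{Q-1}Q ,
$$
and the corresponding lower limit is at least $(Q-1)/Q^2$.
\end{theorem}

\begin{proof}
The upper bounds follow from Proposition~\ref{upper}. Let $1<p<Q<s$, and replace $X$ by the cone over an $s$-regular metric on its boundary. Given a large $n$, take $\gamma$ and $x_0$ from Proposition~\ref{paths} with $K>n$. Apply Lemma~\ref{route} with base vertex $x_0$ and $t=C_1n^{-1/q}$, where $C_1$ ensures $|U|\le n$. Then $\gamma$ always avoids $A$.

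Let $\nu$ be the law of $\pi(y_0)$, and let $\theta=c_2t^{1-1/s}$ with $c_2$ small. Take $S$ from Lemma~\ref{cutting}, and add $x_0$ to it. We claim that
\begin{equation}\label{big}
|S|>1/(2t).
\end{equation}
Suppose not. Then $\gamma^*$ avoids $S$ with probability at least $1/2$, and in that case $\pi(\gamma)$ lies in a single component of $U-S$. Call a component {\it used} if it contains $\pi(\gamma)$ for some outcome of $\gamma$. Components have $\nu$-mass at most $\theta$, so at least $1/(2\theta)$ of them are used.

Fix a used component $D$ and a corresponding $\gamma$. For $y\in\gamma$, walk back along $[x_0,y]$ from $\pi(y)$, and let $u(y)$ be the first vertex of $S$ met. The walk stays in $U$, so $u(y)$ is adjacent to $D$. Also $u=u(y)$ is within bounded distance of an ancestor of $y$ whose level is at least that of $x_0$. Hence
$$r(u)\le Cr(x_0),\qquad r(y)+|\xi_u-\xi_y|\le Cr(u).$$
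The function $y\mapsto|\xi_y-\xi_{y_0}|$ goes from $0$ to at least $r(x_0)$ along $\gamma$, in steps of size at most $Cr(y)$. So the intervals with centers $|\xi_u-\xi_{y_0}|$ and radii $Cr(u)$ cover $[0,r(x_0)]$. It follows that the distinct vertices $u(y)$ satisfy $\sum r(u)\ge c\,r(x_0)$.

All these vertices lie in $B(\xi_{x_0},Cr(x_0))$, and each is adjacent to boundedly many components. Summing over the used components and applying (\ref{box}), we obtain
$$\frac1{2\theta}\le C|S|^{1-1/s}\le Ct^{-(1-1/s)} .$$
This is false if $c_2$ is small enough, which proves (\ref{big}).

The first bound of Lemma~\ref{cutting} now gives $\sep_X(n)\ge c\,n^{1/(qs)}/\log n$. Letting $p,s\to Q$ proves the statement about the lower limit.

Next suppose that $\sep_X(m)\le C_0m^\alpha$ for all $m$, with $\alpha\le1$. The second bound of Lemma~\ref{cutting} gives
$$t^{-1}\le C(\log n)\,t^{-q\alpha}\,t^{-(1-\alpha)(1-1/s)}$$
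for all large $n$. Therefore $q\alpha+(1-\alpha)(1-1/s)\ge1$, that is,
$$\alpha\ge\frac{p-1}{s+p-1}.$$
Let $p,s\to Q$ again.
\end{proof}

Hyperbolic groups attain the upper bound, by Theorem~\ref{main}. The lower bound on the upper limit is attained by round trees. Fix integers $a,b\ge2$. The {\it round tree} $T_{a,b}$ has at level $k$ the pairs $(I,w)$, where $I\subset[0,1]$ is a closed $a$-adic interval of length $a^{-k}$, and $w$ is a word of length $k$ in $b$ letters. Join each vertex to its parent, obtained by taking the parent interval and deleting the last letter. Also join $(I,w)$ to $(I',w)$ when $I$ and $I'$ are adjacent.

This is a full hyperbolic graph with $Q=1+\log b/\log a$. Hume and Mackay proved that its separation is at least $cn^{(Q-1)/(2Q-1)}$ \cite[Sections 3 and 4]{HM2}. We show that their bound is exact.

\begin{proposition}
$\sep_{T_{a,b}}(n)\asymp n^{(Q-1)/(2Q-1)}$.
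\end{proposition}

\begin{proof}
Let $|U|=n$ and $m=\lceil n^{(Q-1)/(2Q-1)}\rceil$. A {\it box} of level $k$ is the set of descendants of a row of at most $2m$ consecutive vertices of level $k$ with the same word. Choose a box $B$ of largest level $k$ with $|B\cap U|>n/2$. Let $w$ be the word of its top row, and let $J$ be the interval which that row spans.

Put $\lambda=ma^{-k-1}$, and choose $\tau$ uniformly in $[0,\lambda)$. Mark the boundedly many points of $\tau+\lambda\mathbb Z$ within distance $\lambda$ of $J$. Among the vertices $(I,w')$ of $U$ whose word begins with $w$, remove:
\begin{itemize}
\item those of level $k$ or $k+1$ with $I$ within distance $\lambda$ of $J$, of which there are at most $Cm$;
\item those of level greater than $k+1$ for which $I$ contains a marked point.
\end{itemize}
A component that meets $B$ is now confined between two consecutive marked points, below a single word of length $k+1$. So it lies in a box of level $k+1$, and has at most $n/2$ vertices. The components that miss $B$ are also small.

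At level $k+1+j$, with $j\ge1$, at most $Cb^j$ vertices are removed, and each vertex is removed with probability at most $a^{-j}/m$. Use the first bound when $b^j<m$. Use the second when $b^j\ge m$, in which case $a^j\ge m^{1/(Q-1)}$. The expected number of removed vertices is then at most
$$Cm+n\,m^{-1-1/(Q-1)}\le Cm. \qedhere$$
\end{proof}

\begin{question}
Does the bound $(Q-1)/(2Q-1)$ in Theorem~\ref{graphs} hold for the lower limit as well?
\end{question}

\section{Regular maps}\label{s.reg}

Hume and Mackay \cite{HM2} asked whether the following holds. They showed that it does when the conformal dimension of $\partial G$ is attained, extending results in \cite{HMT2}.

\begin{corollary}
Let $G$ and $G'$ be hyperbolic groups, with $G$ not virtually free. If there is a regular map from $G$ to $G'$, then
$$\Confdim(\partial G)\le\Confdim(\partial G').$$
In particular, this holds if $G$ coarsely embeds in $G'$, or if $G$ is a subgroup of $G'$, quasiconvex or not.
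\end{corollary}

\begin{proof}
By the gap theorem of \cite{BST}, $\sep_G$ is unbounded. Hence so is $\sep_{G'}$, and $G'$ is not virtually free. Now use monotonicity of separation, and Theorem~\ref{main} for both groups.
\end{proof}

The Poincar\'e profiles $\Lambda^p_G$ of \cite{HMT1} are the $L^p$ analogues of separation. Their critical exponent is
$$p_\Lambda(G)=\inf\{p\ge1:\Lambda_G^p(n)=O(n^{1-1/p})\}.$$
We use two known facts: $\sep_G(n)\le C\Lambda^p_G(Cn)$ for $1\le p<\infty$ \cite{HMT1}, and $p_\Lambda(G)\le\Confdim(\partial G)$ when the latter is at least $1$ \cite[Theorem 5.16]{HMT2}.

\begin{corollary}
If $G$ is hyperbolic and not virtually free, then $p_\Lambda(G)=\Confdim(\partial G)$.
\end{corollary}

\begin{proof}
Let $Q=\Confdim(\partial G)$ and $1\le p<Q$. Theorem~\ref{main} gives $\Lambda_G^p(n)\ge n^{1-1/Q-o(1)}$, which is not $O(n^{1-1/p})$. Hence $p_\Lambda(G)\ge Q$.
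\end{proof}

\end{document}
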